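\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\RR{\mathbb R}\def\mS{\mathfrak S}\def\mX{\mathfrak X}
\def\mg{\mathfrak g}\def\ms{\mathfrak s}\def\mn{\mathfrak n}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cF{\mathcal F}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cW{\mathcal W}\def\cX{\mathcal X}
\def\eps{\varepsilon}\def\les{\lesssim}\def\lea{\lessapprox}
\def\wt{\widetilde}\def\wh{\widehat}\def\Tr{\operatorname{Tr}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Nonlinear Landau damping for the Hartree equation\\ with Coulomb interaction in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
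\maketitle

\begin{abstract}
We prove that a homogeneous quantum gas in the plane is asymptotically stable under the nonlinear Hartree dynamics with unscreened Coulomb repulsion. The result covers the Fermi--Dirac, Bose--Einstein and Boltzmann equilibria at any positive temperature, and all small, smooth, localized perturbations of finite electrostatic energy. The density decays in $L^4$ at essentially the Klein--Gordon rate, and the density matrix scatters in the Hilbert--Schmidt norm. In two dimensions the field of the plasmons is not integrable in time, and it is in exact resonance with the fast particles. We control this resonance through its transversality, and by comparing the number of resonant particles with the Landau damping rate.
\end{abstract}

\tableofcontents

\section{Introduction}

We study a gas of infinitely many particles in $\RR^2$, whose density matrix evolves by
\begin{equation}\label{Hartree}
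i\partial_t\gamma=[-\Delta+V,\gamma],\qquad -\Delta V=\rho_{\gamma-\mu},\qquad \gamma_{|t=0}=\mu+Q_0 .
\end{equation}
Here $\rho_A(x)=A(x,x)$, and $\mu=\mu(-\Delta)$ is a translation-invariant equilibrium. Its density $\rho_\mu=(2\pi)^{-2}\int\mu(|p|^2)dp$ is neutralized by a fixed background. The pair potential is the planar Coulomb potential $-\frac1{2\pi}\log|x|$. The question is whether a locally perturbed gas returns to equilibrium.

For short-range potentials, Lewin and Sabin developed the Cauchy theory \cite{LS1} and proved the return to equilibrium in two dimensions \cite{LS2}; see \cite{CHP,CdS,You,Smith,BHS} for later results. These stability results need the dielectric function to be bounded away from zero. Nguyen and You \cite{NY} showed that this bound always fails for the Coulomb potential. The linearized flow then carries {\em plasmons}, which oscillate near the frequency $\omega_0=\sqrt{2\rho_\mu}$ and disperse at the rate $t^{-d(1/2-1/r)}$ in $L^r(\RR^d)$, $d\ge2$. Linear bounds that are uniform in the Planck constant were obtained for $d=3$ in \cite{BGLN}. Both works leave the nonlinear problem open.

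For the classical Vlasov--Poisson system in $\RR^3$, nonlinear damping is known near the Poisson equilibrium \cite{IPWW,NWZ} and, in a recent preprint, near the Maxwellian \cite{Max}. See also \cite{Toan} for the Vlasov--Klein--Gordon system. In $\RR^2$, the closest result is that of Ionescu and Nguyen \cite{IN}. It concerns the Poisson equilibrium, whose heavy tail damps the wave number $k$ at the rate $|k|$. For a thermal equilibrium the rate is of order $e^{-c/|k|^2}$. The fluid and single wave function models of \cite{IP,LW,SP} have similar oscillations, but no resonant particles.

This paper solves the nonlinear problem for thermal equilibria in dimension two, where dispersion is the weakest among the cases considered in \cite{NY}.

\subsection{Equilibria}\label{sec-mu}

We assume that $\mu\in C^\infty([0,\infty))$ and that, for some $\beta,c>0$,
\begin{equation}\label{mu}
-\mu'(e)\ge c\,e^{-\beta e},\qquad |\mu^{(j)}(e)|\le C_j\,e^{-\beta e}\quad (j\ge0).
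\end{equation}
This holds for positive multiples of the Fermi--Dirac distribution with any chemical potential, of the Bose--Einstein distribution with negative chemical potential, and of the Maxwellian. There is no smallness condition on the density or on the coupling.

\subsection{Main result}

By a solution we mean a real potential with $V\in L^2_{loc}([0,\infty);L^4)$ and $\nabla V\in L^2_{loc}([0,\infty);H^2)$ such that $\gamma(t)=U(t)(\mu+Q_0)U(t)^*$ satisfies $-\Delta V=\rho_{\gamma-\mu}$, where $U$ is the propagator of $-\Delta+V$. We write $\mS^r$ for the Schatten classes.

\begin{theorem}\label{main}
Let $\mu$ be as in Section \ref{sec-mu} and let $\eta>0$. Let $Q_0$ be self-adjoint with $\Tr Q_0=0$, and suppose that
$$\eps_0:=\|\jb{(x,y)}^{10}Q_0(x,y)\|_{H^{10}(\RR^4)}$$
is sufficiently small. Then \eqref{Hartree} has a unique global solution, and the following hold for $t\ge0$.
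\begin{itemize}
\item {\em Decay.} $\|\rho_{\gamma(t)-\mu}\|_{L^4\cap L^\infty}\les\eps_0\jb t^{-1/2+\eta}$.
\item {\em Plasmons.} The field splits as $-\nabla V=E^{osc}+E^r$, where the spacetime spectrum of $E^{osc}$ lies near $(\pm\omega_0,0)$, and
$$\|E^{osc}(t)\|_{L^4}\les\eps_0\jb t^{-1/2+\eta},\qquad \lim_{t\to\infty}\|E^{osc}(t)\|_{L^2}=0,\qquad \|\jb t^{1/2-\eta}E^r\|_{L^2_tH^2_x}\les\eps_0 .$$
\item {\em Scattering.} The operator $e^{-it\Delta}(\gamma(t)-\mu)e^{it\Delta}$ converges in $\mS^2$. Its distance to the limit in $\mS^4$ is $O(\eps_0\jb t^{-1/2+\eta})$.
\end{itemize}
\end{theorem}

The condition $\Tr Q_0=0$ is necessary for $\nabla V\in L^2(\RR^2)$. Up to $\eta$, the $L^4$ rate is the linear rate of \cite{NY}. We do not obtain the linear rate in $L^\infty$, and we treat neither zero temperature nor the potential $|x|^{-1}$ in the plane.

Let us describe the proof. A unitary normal form, in the spirit of \cite{Shatah}, removes the nonresonant action of the plasmons. What remains is the absorption or emission of a plasmon of frequency $\omega(k)$ by a particle with $|p+k|^2-|p|^2=\omega(k)$. Such a particle is much faster than the plasmon and crosses the resonance transversally. On the time interval $t\approx T$ this gains almost $T^{-1/8}$, uniformly in $p$. That gain alone does not control the infinite background. However, the number of background particles in resonance with $k$ is essentially the damping rate $\Gamma(k)$, and $\Gamma^{1/2}e^{-t\Gamma}\les t^{-1/2}$ however small $\Gamma$ is. We use this fact by evolving $\mu^{1/2}$ instead of $\mu$.

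The fixed point on $V$ and the use of the Strichartz inequality of \cite{FLLS} follow \cite{LS2}. Square roots of density matrices are used in \cite{CLS}, and in the form of random fields in \cite{CdS}. The moment identity of Section \ref{sec-res} is the quantum version of one in \cite{NWZ,IN}. The plasmon norms are damped versions of those of \cite{Bourgain}, and Section \ref{sec-Landau} is related to the convolution estimates of \cite{BHT}.

\subsection{Notation}\label{sec-not}

We fix $0<\kappa\ll\delta\ll\eta\le10^{-4}$. The letters $S,T$ denote dyadic numbers $\ge1$. We write $X\lea Y$ for $X\les T^{C\delta}Y$ with an absolute constant $C$. A term is {\em negligible} if it is $O(T^{-M})$ for every $M$.

Let $1=\sum_T\psi_T(t)$, where $\psi_1$ is supported in $I_1=(-\infty,2]$ and $\psi_T=\psi(t/T)$ is supported in $I_T=[T/2,2T]$ for $T\ge2$. Let $\psi_T^*=\psi^*(t/T)$, where $\psi^*\in C_c^\infty(1/8,8)$ equals one on $[1/4,4]$. For $T=1$ our estimates only express local integrability and rapid decay as $t\to-\infty$, so we write the proofs for large $T$.

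The spacetime Fourier transform is $\wh F(\tau,k)=\int e^{i\tau t-ik\cdot x}F\,dtdx$. A Fourier multiplier acting on a function is denoted by its symbol. A function is {\em causal} if it vanishes for $t<0$, and {\em band-limited} if its spectrum lies in $|k|\le2$. The radial cutoff $\chi(k)$ equals one for $|k|\le1$ and vanishes for $|k|\ge2$.

We set $p=-i\nabla$, $L=1-\Delta$, $m=\mu(|p|^2)^{1/2}$ and $m_1=m^{1-\delta}$. The class $\cS_\theta$ consists of the smooth $b(p)$ with $|\partial^\alpha b|\les\jb p^{C_\alpha}m^\theta$. The operator $a\circ A$ is obtained by multiplying the momentum kernel $A(q,p)$ by $a(q,p)$. For a function $F$ and an operator $A$,
$$\wt F(t)=e^{-it\Delta}F(t)e^{it\Delta},\qquad \rho[A](t)=\rho_{e^{it\Delta}A(t)e^{-it\Delta}} .$$
Mixed norms such as $\|A\|_{L^4_xL^2_y}$ refer to the kernel $A(x,y)$. We use the weights
\begin{equation}\label{weights}
w_T=\frac{\jb x^{1/2}}{\jb{x/T}^{1/2}},\qquad \varpi_T=\jb{x/T}^{\nu},\quad\nu=\tfrac12-\delta;\qquad w_T\varpi_T\les T^\delta\varpi_1,\quad \varpi_1\les T^{1/2}\varpi_T .
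\end{equation}
To {\em insert the weight} $\varpi_T^{\pm1}$ in a linear estimate means to obtain the estimate with $\jb{x/T}^{\pm1}$ by commuting with $x/T$, and then to interpolate. The relevant identities are
\begin{equation}\label{comm}
e^{-it\Delta}xe^{it\Delta}=x+2tp,\qquad [p,\wt F]=-i\wt{\nabla F},\qquad [x,\wt F]=2it\,\wt{\nabla F}.
\end{equation}

\section{Fourier--Laplace approach}

\subsection{Dispersion relation}

The linear response to a causal potential is $Q^\ell(t)=-i\int_{-\infty}^t[\wt V,\mu]ds$. The Fourier transform of $-\Delta V-\rho[Q^\ell]$ is $|k|^2D\wh V$, where, for $\Im\tau>0$,
\begin{equation}\label{D}
\begin{aligned}
D(\tau,k)&=1+\frac2{|k|^2}\int_0^\infty e^{i\tau t}\sin(t|k|^2)\check\mu(2tk)\,dt\\
&=1+\frac1{4\pi^2|k|^2}\int\frac{2p\cdot k\,\big(\mu(|p+\frac k2|^2)-\mu(|p-\frac k2|^2)\big)}{\tau^2-(2p\cdot k)^2}\,dp
\end{aligned}
\end{equation}
and $\check\mu(y)=(2\pi)^{-2}\int e^{iy\cdot p}\mu(|p|^2)dp$. We call $\mn(\tau,k)$ a {\em symbol of order $j$} if $|\partial^\alpha\mn|\les\min(|(\tau,k)|,1)^{j-|\alpha|}$ on $\RR^3\setminus\{0\}$.

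\begin{lemma}\label{lem-D}
For $k\ne0$, $D$ has no zero with $\Im\tau\ge0$. The function $(1-\chi)/D$ is a symbol of order $0$. So is $\chi(1-i\tau)^2/((\tau^2+|k|^2)D)$, away from the points $(\pm\omega_0,0)$. Near $(\omega_0,0)$ we have $D=c(\tau,k)(\tau-\zeta(k))$ with smooth $c\neq0$ and smooth $\zeta=\omega-i\Gamma$, where
\begin{equation}\label{zeta}
\omega=\omega_0+c_0|k|^2+O(|k|^3),\qquad \Gamma\approx|k|^{-3}e^{-\beta\omega_0^2/4|k|^2},\qquad |\partial^\alpha\Gamma|\les_{\alpha,\theta}\Gamma^{1-\theta}
\end{equation}
for some $c_0>0$ and every $\theta>0$.
\end{lemma}

\begin{proof}
The numerator in \eqref{D} is nonpositive. Hence $\Im D\ne0$ if $\tau^2\notin\RR$, and $D\ge1$ if $\tau^2\le0$. For real $\tau\ne0$,
\begin{equation}\label{ImD}
\Im D=\frac1{4\pi|k|^2}\int\delta_0(\tau-2p\cdot k)\Big(\mu(|p-\tfrac k2|^2)-\mu(|p-\tfrac k2|^2+\tau)\Big)dp\ne0 .
\end{equation}
For $|k|\ge1$, all derivatives of $D-1$ are $O(|k|^{-3})$, and $D\to1$ as $\tau\to\infty$.

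For $|k|\le2$ we use the following fact. If $\Psi(y,l)$ is Schwartz in $y$ and smooth in $l$, then
\begin{equation}\label{hom}
\int_0^\infty e^{i\tau t}t^j\Psi(tk,l)\,dt
\end{equation}
is homogeneous of degree $-1-j$ in $(\tau,k)$ and smooth for $(\tau,k)\ne0$. Near $k=0$, the smoothness follows by repeated integration by parts. Now $D=1+J(\tau,k,k)$, where $J$ is \eqref{hom} with $j=1$ and $\Psi=2\check\mu(2y)\sin(y\cdot l)/(y\cdot l)$. We have $J(\tau,0,0)=-\omega_0^2/\tau^2$. Also $J(\tau,k,0)\ne0$ for $k\ne0$, by the above sign argument with the difference of $\mu$ replaced by $2p\cdot k\,\mu'(|p|^2)$. Thus $|(\tau^2+|k|^2)D|$ is bounded below near the origin, and the symbol bounds follow.

Near $(\omega_0,0)$, $D=1-\omega_0^2\tau^{-2}-c_1|k|^2\tau^{-4}+O(|k|^4)$ with $c_1>0$. The Malgrange preparation theorem for complex-valued smooth functions with a simple zero in $\tau$ \cite[Theorem 7.5.5]{Hor} gives the factorization, with $c(\omega_0,0)=2/\omega_0$. Let $\omega_1(k)$ be the zero of $\Re D$. Then $\omega_1-\zeta=i\Im D/c$ at $(\omega_1,k)$, so \eqref{mu} and \eqref{ImD} give the first two claims in \eqref{zeta}. Finally, $\Gamma$ is comparable to $\Gamma(k)$ on a disc of radius $r\ll|k|^3$ about $k$. Interpolation on this disc gives $|\partial^\alpha\Gamma|\les r^{-|\alpha|}(\Gamma+r^M)$, and we take $r=\Gamma^{1/M}$.
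\end{proof}

\subsection{Resolvent equation}\label{sec-res}

Given a causal $V$, let $i\Omega'=\wt V\Omega$ with $\Omega(-\infty)=1$, and set
$$Q=\Omega(\mu+1_{t\ge0}Q_0)\Omega^*-\mu,\qquad N_{\alpha\alpha'}=\rho[p^\alpha(Q-Q^\ell)p^{\alpha'}],\qquad|\alpha|,|\alpha'|\le1 .$$
Write $N=N_{00}$, $\mathcal J_a=2\Re N_{e_a0}$ and $\mathcal T_{ab}=N_{e_ae_b}$. Let $\rho_0=\rho_{Q_0}$ and $j_0=2\Re\rho_{pQ_0}$. We subtract the local conservation laws of mass and momentum for $Q^\ell$ from those for $Q$. This gives
\begin{align*}
\partial_tN&=-\operatorname{div}\mathcal J+\rho_0\delta_0(t),\\
(\partial_t^2+\Delta^2)N&=4\partial_a\partial_b\mathcal T_{ab}+2\operatorname{div}(\rho[Q]\nabla V)+\rho_0\delta_0'(t)-\operatorname{div}j_0\,\delta_0(t).
\end{align*}
Put $\mathfrak d=\rho[Q]+\Delta V$ and $\mathbf R=\nabla/|\nabla|$. Then $(\partial_t+|\nabla|)^2N=-\Delta F+2\operatorname{div}(\mathfrak d\nabla V)$, where
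\begin{equation}\label{F}
\begin{aligned}
F={}&(1+\Delta)N-2\mathbf R\cdot\mathcal J+\mathbf R_a\mathbf R_b(4\mathcal T_{ab}-2\partial_aV\partial_bV)-|\nabla V|^2\\
&+(-\Delta)^{-1}\big(\rho_0\delta_0'+(2|\nabla|\rho_0-\operatorname{div}j_0)\delta_0\big).
\end{aligned}
\end{equation}
We define a real causal function $\Phi(V)$ by
\begin{equation}\label{Phi}
\wh{\Phi(V)}=\frac{(1-\chi)\wh N}{|k|^2D}+\frac{\chi\wh F}{(|k|-i\tau)^2D}.
\end{equation}
If $V=\Phi(V)$, then
$$\mathfrak d(t)=2\int_0^t(t-s)e^{-(t-s)|\nabla|}\chi\operatorname{div}(\mathfrak d\nabla V)(s)\,ds,$$
and Gronwall's inequality in $L^2$ gives $\mathfrak d=0$. A fixed point of $\Phi$ therefore solves \eqref{Hartree}.

\section{Green function}

\subsection{Function spaces}

Let $\Pi_+(\tau,k)$ be a real cutoff, equal to one near $(\omega_0,0)$ and supported in the box $|\tau-\omega_0|\le\delta\omega_0$, $|k|\le\kappa$. Let $\Pi_+^*$ equal one on this box and be supported in its double. Set $\Pi=\Pi_+(\tau,k)+\Pi_+(-\tau,-k)$ and, for $|k|\le3\kappa$,
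$$\Lambda_T=(|\tau-\zeta(k)|^2+T^{-2})^{1/4},\qquad G(k)=\exp\Big(-(1-12\delta)\frac{\beta\omega_0^2}{8|k|^2}\Big).$$
By \eqref{zeta}, $G\les\Gamma^{1/2-6\delta}$ and $|\nabla G|\les\Gamma^{1/2-7\delta}$. For a Banach space $E$, let $\cA(E)$ be the space of functions $\int e^{i\sigma t}d\lambda(\sigma)$, normed by the total variation of the $E$-valued measure $\lambda$. We write $L^2_T=\varpi_T^{-1}L^2(\RR^2)$. The regular field, the forcing and the plasmons are measured by
\begin{align*}
\|F\|_{\cR^j}&=\sum_{|\alpha|\le j}\|\jb t^{1/2-\eta}\jb{x/\jb t}^\nu\partial_x^\alpha F\|_{L^2_{t,x}},\qquad\cR=\cR^0,\\
\|F\|_\cF&=\|F\|_\cR+\sup_{T\ge2}T^{1/2-10\delta}\|\varpi_T\Lambda_T^{-1}\Pi_+^*(\psi_TF)\|_{L^2_{t,x}},\\
\|u\|_\cP&=\sup_{t\le2}\|u(t)\|_{L^2_1}+\sup_{T\ge2}T^{-30\delta}\Big(\|f_T\|_{\cA(L^2_1)}+T^{\frac12}\|Gf_T\|_{\cA(L^2_1)+L^2_tL^2_T}+T^{\frac12}\|G^2f_T\|_{L^2_tL^2_T}\Big),
\end{align*}
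where $f_T=\psi_T^*e^{it\omega}u$. Let $\mX_0$ be the Banach space of real causal $V$ with norm $\|(1-\Pi)V\|_{\cR^3}+\|\Pi_+V\|_\cP$.

The squared weight of $\cR$ is comparable to $\jb t^{2\delta-2\eta}\jb{(t,x)}^{2\nu}$. It is a quotient of two $A_1$ weights, so it lies in $A_2(\RR^3)$. It also lies in $A_2(\RR^2)$, uniformly in $t$. Singular integrals are bounded on $L^2$ with an $A_2$ weight \cite[Chapter V]{Stein}, and multipliers with bounded derivatives preserve polynomial weights. Hence symbols of order $0$ are bounded on $\cR^j$, and $\mathbf R$ is bounded on $\mX_0$.

\begin{lemma}\label{lem-emb}
Let $u$ have spectrum in a fixed bounded set on which $|k|\le2\kappa$, and let $\|\varpi_T^{\theta}\Lambda_Tu\|_{L^2}\le1$, $\theta=\pm1$. Then $\|\varpi_T^\theta u\|_{L^2}\les T^{1/2}$ and $\|\varpi_T^\theta Gu\|_{L^2}\les T^{7\delta}$. For $\varphi\in C_c^\infty(\RR)$,
$$\|\varphi(t/T)\varpi_T^\theta e^{it\omega}u\|_{\cA(L^2)}+\|\varphi(t/T)\varpi_T^\theta u\|_{L^4_{t,x}\cap L^\infty_t(L^2\cap L^\infty)}\les\log T .$$
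\end{lemma}

\begin{proof}
Without weights, the first two bounds follow from $\Lambda_T\gtrsim(\Gamma+T^{-1})^{1/2}$. The bound in $\cA$ is the Cauchy--Schwarz inequality in $\tau-\omega(k)$. It implies the others by the Bernstein and Strichartz inequalities, as $\nabla^2\omega$ is nondegenerate. The weight can be inserted because $|\nabla_k\Lambda_T|\les T\Lambda_T$.
\end{proof}

\subsection{Bounds on the Green function}

\begin{proposition}\label{prop-G}
On real causal functions, $(1-\chi)/(|k|^2D)$ maps $\cR^1$ to $\mX_0$, and $\chi(1-i\tau)^j/((|k|-i\tau)^2D)$ maps $\cF$ to $\mX_0$ for $j=0,2$. Each output $V$ satisfies $\|\Pi_+V(t)\|_{L^2}\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Causality and the bounds on $(1-\Pi)V$ follow from Lemma \ref{lem-D} and
\begin{equation}\label{split}
\frac1{(|k|-i\tau)^2}=\frac{|k|^2-\tau^2+2i\tau k\cdot(k/|k|)}{(\tau^2+|k|^2)^2}.
\end{equation}
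Let $\|F\|_\cF\le1$. We have $\Pi_+V=\sum_Su_S$, where $u_S$ is the forward solution of $(i\partial_t-\zeta)u_S=H_S$, and $H_S=\Pi_+c(\psi_SF)$ for a smooth symbol $c$. Outside $[S/4,4S]$, $\|H_S(t)\|_{L^2_1}\les(S+|t|)^{-M}$. Up to negligible errors we may thus replace $H_S$ by $\psi_S^*H_S$, and ignore the large time frequencies that this creates. Since $|\tau-\zeta+i/S|\approx\Lambda_S^2$, and $\Lambda_S$ varies slowly on the scale $1/S$,
$$\|\varpi_S\Lambda_S(e^{-t/S}u_S)\|_{L^2}\les\|\varpi_S\Lambda_S^{-1}(e^{-t/S}\psi_S^*H_S)\|_{L^2}\les S^{-1/2+10\delta}.$$
Lemma \ref{lem-emb} now gives the bounds required in $\cP$ for $T\approx S$. It also gives $\|e^{8iS\omega}u_S(8S)\|_{L^2_1}\les S^{11\delta}$.

For $T\gg S$ we use $u_S(t)=e^{-i(t-8S)\zeta}u_S(8S)$. By \eqref{zeta},
$$\|(T\partial_t)^l\big(G^je^{-(t-8S)\Gamma}\big)\|_{C^1_k}\les T^{-j/2+14\delta}\qquad(t\approx T,\ \ j,l\le2).$$
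Summation in $S$ proves the bound in $\cP$. Finally, $\sup_t\|u_S(t)\|_{L^2}$ is summable in $S$, and each $u_S(t)$ tends to zero in $L^2$ because $\Gamma>0$ for $k\neq0$.
\end{proof}

\subsection{Oscillatory field}

The dipole moment and the total current of $Q_0$ produce potentials with a $|x|^{-1}$ tail. They are spanned by the four functions
$$\wh V_{aj}=\frac{ik_a}{|k|^2}\,\frac{\chi\,(-i\tau)^j}{(|k|-i\tau)^2D},\qquad a=1,2,\quad j=0,1 .$$
Let $\mX=\mX_0\oplus\operatorname{span}\{V_{aj}\}$. We expand $\wh\rho_0$ and $\wh j_0$ at $k=0$ and use $\wh\rho_0(0)=0$. By Proposition \ref{prop-G}, the second line of \eqref{F} contributes to $\Phi$ a fixed element of $\mX$ of norm $O(\eps_0)$.

\begin{lemma}\label{lem-V}
Let $\|V\|_\mX=\eps$, $v=\Pi_+V$ and $V^{osc}=v+\bar v$. Then $V=V^{osc}+V^r+W$, where $W$ is band-limited and
$$\|V^r\|_{\cR^3}+\|\nabla v\|_\cP\les\eps,\qquad|\partial_x^\alpha W|\les\eps\jb t^{-M}\jb x^{-1-|\alpha|}.$$
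Moreover $v=v_0+v_d$, where $\|v_0\|_\cP\les\eps$ and the spatial Fourier transform of $e^{it\omega}v_d$ is $|k|^{-2}k\cdot d(t,k)$. For $t\approx T$ we have $|(T\partial_t)^l\partial_k^\alpha d|\lea\eps$ and
\begin{equation}\label{vdecay}
\|v(t)\|_{L^\infty}+\|\varpi_T\nabla v(t)\|_{L^4}\lea\eps T^{-1/2},\qquad\|v(t)\|_{L^4}\lea\eps T^{-1/4}.
\end{equation}
All these components decay rapidly as $t\to-\infty$.
\end{lemma}

\begin{proof}
For $V\in\mX_0$ take $W=v_d=0$, and split $e^{it\omega}v$ at $|x|=T$. The $L^{4/3}\to L^4$ dispersive estimate for the inner part and Bernstein's inequality for the outer part give $\|\varpi_Tv\|_{L^4}\lea\eps T^{-1/2}$. The decay at $-\infty$ follows from causality.

Now let $V=V_{aj}$. Proposition \ref{prop-G} applies to $\nabla V$, which gives the bounds on $\nabla v$. We have $d=\int_{-\infty}^te^{-(t-s)\Gamma}c(s,k)ds$ with $c$ Schwartz, so \eqref{zeta} gives the bounds on $d$. The part of $v$ with $|k|\approx\lambda$ is $\lea\lambda^{-1}\min(\lambda^2,T^{-1})$ in $L^\infty$, and $\lea1$ in $L^2$. Interpolation and summation yield \eqref{vdecay}.

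Write $(1-\Pi)\wh V=ik_a|k|^{-2}\mn(\tau,k)$, and set $\wh W=ik_a|k|^{-2}\chi(k)\mn(\tau,0)$. Here $\mn(\tau,0)=(1-\Pi(\tau,0))(-i\tau)^j/(\omega_0^2-\tau^2)$ has a bounded, rapidly decreasing inverse transform. By \eqref{split}, $\mn=\mn_0+|k|\mn_1$ with symbols of orders $0$ and $-1$. The symbol $\mn_0-\chi\mn(\tau,0)$ vanishes at $k=0$, so it is $k$ times a symbol of order $-1$. Hence $V^r$ is a sum of Riesz transforms of functions whose Fourier transforms are symbols of order $-1$, supported in $|k|\le2$, with derivatives $O(|\tau|^{-1})$ at infinity. Such functions are locally square integrable and $O(|(t,x)|^{-2})$ at infinity. They lie in $\cR^3$ because $\nu<1/2$.
\end{proof}

\section{Linear decay}

\subsection{Phase mixing for free gases}

For $r=2,4$ define
$$\|A\|_{\cX^r_T}=\|\varpi_TLAL\|_{\mS^r}+\|LAL\varpi_T\|_{\mS^r},\qquad\cX^r=\cX^r_1 .$$
These norms decrease with $T$, and
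\begin{equation}\label{prod}
\|A\|_{\cX^r}\les T^{1/2}\|A\|_{\cX^r_T},\qquad\|A_1A_2\|_{\cX^2_T}\les\|A_1\|_{\cX^4_T}\|A_2\|_{\cX^4_T}.
\end{equation}
We use three known inequalities. For $2\le r\le\infty$,
\begin{equation}\label{KSS}
\begin{gathered}
\|f(x)g(p)\|_{\mS^r}\les\|f\|_{L^r}\|g\|_{L^r},\qquad\|fe^{it\Delta}g\|_{\mS^r}\les|t|^{-2/r}\|f\|_{L^r}\|g\|_{L^r},\\
\Big\|\int\wt F\,dt\Big\|_{\mS^4}\les\|F\|_{L^2(\RR\times\RR^2)} .
\end{gathered}
\end{equation}
The first two follow by interpolation between $r=2$ and $r=\infty$. The third is the dual Strichartz inequality of \cite{FLLS}. A {\em null multiplier} is a smooth function $a(q,p)$ with $a(p,p)=0$, all of whose derivatives are $O(\jb p^{-M})$ for every $M$.

\begin{lemma}\label{lem-free}
Let $a$ be a null multiplier, $b(p)$ a Schwartz function and $|\alpha|\le1$.

(a) If $F$ is supported in $t\approx T$ and $K=\int\wt Fdt$, then
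$$\|Kb\|_{\cX^4_T}+\|a\circ K\|_{\cX^2_T}\les\|\varpi_TF\|_{L^2_tH^3},$$
$$\|\varpi_T^{-1}bK\|_{\mS^4}\les\|\varpi_T^{-1}F\|_{L^2},\qquad\|\varpi_1^{-1}Kb\varpi_T\|_{\mS^4}\lea T^{-1/4}\|\varpi_TF\|_{L^2}.$$

(b) For $t\approx T$, $\|\varpi_Te^{it\Delta}A\|_{L^4_xL^2_y}\lea T^{-1/2}\|\varpi_1\jb pA\|_{\mS^4}$.

(c) For constant $A$, $\|\varpi_T\rho[a\circ(p^\alpha A)]\|_{L^2(t\approx T;L^2)}\les T^{-1/2+\delta}\|A\|_{\cX^2}$. Here $M=20$ suffices.

(d) The map $F\mapsto\rho[a\circ\int_{-\infty}^t\wt Fds]$ is bounded on $\cR$.
\end{lemma}

\begin{proof}
(a) The momentum kernel of $K$ is a multiple of $\wh F(|q|^2-|p|^2,q-p)$. For fixed $k=q-p$, the change of variable $\tau=2p\cdot k+|k|^2$ costs $|k|^{-1}$, whereas $|a|^2\les\min(|k|,1)^2\jb p^{-M}$. Thus $\|a\circ K\|_{\mS^2}\les\|F\|_{L^2}$. The unweighted $\mS^4$ bounds are in \eqref{KSS}. For the last estimate, split at $|x|=T^{1/2}$. Use the second inequality of \eqref{KSS} with $r=2$ inside, and the third outside.

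We insert the weights by \eqref{comm}. The factors $L$ cost two derivatives of $F$, and $x/T$ costs at most one more. When $x/T$ differentiates $a$, the vanishing at $q=p$ is lost. That term is bounded by $T^{-1}\|F\|_{L^1_tH^2}$.

(b) We have $\|A\|_{L^4L^2}=\sup_{\|f\|_{L^4}=1}\|fA\|_{\mS^2}$. Split at $|x|=T$, and use the second inequality of \eqref{KSS} inside and the first outside. As $1-\nu>1/2$, this gives $\|e^{it\Delta}A\|_{L^4L^2}\lea T^{-1/2}\|w_T\jb p^{1-\nu}A\|_{\mS^4}$. Inserting the weight costs $\varpi_T\jb p^\nu$.

(c) Let $h_k(z)$ be the Fourier transform in $p$ of $(aA)(p+k,p)$. The spatial Fourier transform of $\rho[a\circ A](t)$ has modulus $c|h_k(2tk)|$. The trace inequality on a line gives
$$\int_{t\approx T}|h_k(2tk)|^2dt\les\frac{\|w_Th_k\|_{H^1}^2}{|k|\,T\min(|k|,1)} .$$
The multiplier $a$ supplies a factor $\min(|k|,1)^2$ and absorbs the derivative, and $z$ is the variable $x-y$ of the kernel. Hence $\|\rho[a\circ A]\|_{L^2}\les T^{-1/2}\|w_T(x-y)A\|_{L^2_{x,y}}$. We insert the weight on the right of $A$, where $a$ absorbs $p$. For the term $T^{-1}\nabla_pa$ we use $\|\rho[\nabla_pa\circ A](t)\|_{L^2}\les\|A\|_{\mS^2}$. It remains to note that $w_T(x-y)\varpi_T(y)\les T^\delta(\varpi_1(x)+\varpi_1(y))$.

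(d) This map is the Fourier multiplier
$$\frac1{4\pi^2}\int_0^\infty\!\!\int e^{it(\tau-2p\cdot k)}a(p+\tfrac k2,p-\tfrac k2)\,dpdt.$$
Its derivatives are bounded for $|k|\ge1$. For $|k|\le2$ it is $k$ times a function \eqref{hom} with $j=0$ and $l=k$. So it is a symbol of order $0$.
\end{proof}

\subsection{Landau resonance}\label{sec-Landau}

Let $\chi_\kappa(k)$ be a cutoff that equals one for $|k|\le2\kappa$ and vanishes for $|k|\ge3\kappa$. For $\varphi\in C_c^\infty(1/8,8)$ set
$$K_f=\int\varphi(t/T)e^{i\sigma t}\,\wt F(t)\,dt,\qquad F(t)=e^{-it\omega}\chi_\kappa f.$$
We write $K_f^\#$ for either $K_f$ or $K_f^*$. The momentum kernel satisfies
\begin{equation}\label{kernel}
|K_f(q,p)|\les|\chi_\kappa\wh f|(q-p)\,T\jb{T\Theta}^{-M},\qquad\Theta(q,p)=|q|^2-|p|^2-\omega(q-p)+\sigma .
\end{equation}
If $|\sigma|\le\omega_0/5$ and $|\Theta|\le\omega_0/2$, then
\begin{equation}\label{fast}
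p\cdot(q-p)\gtrsim1,\qquad\text{and hence}\qquad|p|\gtrsim|q-p|^{-1}\gtrsim\kappa^{-1}.
\end{equation}

\begin{lemma}\label{lem-K}
Let $|\sigma|\le\omega_0/10$. Uniformly over the unit discs $\mathbb D$,
\begin{equation}\label{K4}
\|K_f1_{\mathbb D}(p)\|_{\mS^4}\lea\min\big(\|\wh f\|_{L^4},T^{1/4}\|f\|_{L^2}\big).
\end{equation}
Consequently $\|K_f\|\lea T^{1/4}\|f\|_{L^2}$. In addition,
\begin{equation}\label{K1}
\|K_f^\#u\|_{L^2}\les T^{-1/2}\min\big(\|f\|_{L^1}\|u\|_{L^2},\|f\|_{L^2}\|u\|_{L^1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $q,q'$ and let $r=|q-q'|$. Consider $\Theta_1(p)=\Theta(q,p)$ and $\Theta_2(p)=\Theta(q,p)-\Theta(q',p)$ on the convex set where $|p-q|,|p-q'|\le3\kappa$. By \eqref{zeta},
\begin{equation}\label{geom}
\nabla\Theta_1=-2q+O(\kappa),\qquad\nabla\Theta_2=2c_0(q-q')+O(\kappa r),\qquad\Theta_2=2q\cdot(q-q')+O(\kappa r).
\end{equation}

{\em Proof of \eqref{K4}.} Replacing a kernel by a pointwise majorant can only increase its $\mS^4$ norm. We decompose \eqref{kernel} into layers of width $1/T$ in $\Theta$. The layers with $|\Theta|\ge\omega_0/10$ are negligible. It therefore suffices to treat the kernel $K=T|\wh f(q-p)|1_E$, where $E=\{p\in\mathbb D,\ |q-p|\le3\kappa,\ |\Theta|\le1/T\}$ and now $|\sigma|\le\omega_0/5$. On $E$ we have $|p|\approx R$ for some $R\gtrsim\kappa^{-1}$. For $r\ge1/T$ we make two observations.

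First, fix $q,q'$ at distance $\approx r$, and suppose that $(q,p),(q',p)\in E$ for some $p$. Then \eqref{geom} gives $|q\cdot(q-q')|\les r$, so $q-q'$ is almost orthogonal to $q$. The map $(\Theta_1/R,\Theta_2/r)$ is thus uniformly bi-Lipschitz. Inside any disc of radius $Cr$, the set of such $p$ has measure
\begin{equation}\label{meas1}
\les\frac1{TR}\min\Big(\frac1{Tr},r\Big).
\end{equation}

Second, fix $k,k'$ at distance $\approx r$. The set of $p$ with $(p+k,p),(p+k',p)\in E$ lies in two strips, whose intersection has area $\les T^{-2}|k\wedge k'|^{-1}$. If the set contains a point $p$, then \eqref{fast} and \eqref{geom} give
$$|p|\,|k\wedge k'|=|(p\cdot k)(k-k')-(p\cdot(k-k'))k|\gtrsim r .$$
So its measure is
\begin{equation}\label{meas2}
\les R/(T^2r).
\end{equation}
At distances below $1/T$, both bounds hold with $r=1/T$, by the single condition $|\Theta_1|\le1/T$.

Now $\|K\|_{\mS^4}^4=\int K(q,p)K(q',p)K(q',p')K(q,p')$. Transposition replaces $\omega(k)$ by $-\omega(-k)$ and $\sigma$ by $-\sigma$, which does not affect the two observations. So we may assume $|p-p'|\le|q-q'|\approx r$. By symmetry in $p,p'$ we may replace the four factors $|\wh f|$ by $|\wh f(k)|^2|\wh f(k')|^2$, where $k=q-p$ and $k'=q'-p$. We integrate in $p'$ by \eqref{meas1}, and then in $p$ by \eqref{meas2}. Summing over dyadic $1/T\le r\le1$ gives
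$$\|K\|_{\mS^4}^4\les\sum_r\min(r^{-2},T)\iint_{|k-k'|\les r}|\wh f(k)|^2|\wh f(k')|^2\les\log T\,\min\big(\|\wh f\|_{L^4}^4,T\|f\|_{L^2}^4\big).$$
The operator bound follows because $K_f$ only connects neighboring discs.

{\em The case $f\in L^1$.} By superposition and translation we may take $\wh f=1$. By \eqref{fast} we may assume $|q|\gtrsim\kappa^{-1}$. We claim that $|K_fK_f^*(q,q')|\les T\jb{Tr}^{-3}$. Schur's test then gives $\|K_f\|^2\les1/T$.

If $|q\cdot(q-q')|\ge|q|r/2$, then $|\Theta_2|\gtrsim r$, and the claim follows from \eqref{kernel} on integrating in $p$. Otherwise we write the kernel as an integral over $(t,t',p)$. Its phase in $p$ is $(t-t')\Theta_1+t'\Theta_2$. The two gradients in \eqref{geom} are now transversal. So the gradient of the phase is $\gtrsim|t-t'|+Tr$, and its higher derivatives are $\les|t-t'|+Tr$. The $p$ integral is $O(\jb{|t-t'|+Tr}^{-M})$, which proves the claim.

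{\em The case $u\in L^1$.} We may take $u=\delta_0$. The phase of the Fourier transform of $K_fu$ is $t(2q\cdot k-|k|^2-\omega(k)+\sigma)$, which is linear in $q$. Inverting the transform at $x=-Xe$, $|e|=1$, and substituting $t=X/2r$, we find
$$K_fu(-Xe)=\frac cX\int\varphi\Big(\frac X{2rT}\Big)(\chi_\kappa\wh f)(re)\,e^{-iXz(r)}dr,\qquad z(r)=\frac{\omega(re)+r^2-\sigma}{2r}.$$
The function $z$ is monotone, with $|z'|\approx r^{-2}$. By Mellin inversion, $X^{-1/2}\varphi(X/2rT)$ is an absolutely convergent superposition of the functions $(rT)^{-1/2}(X/2rT)^{i\lambda}$. Plancherel's theorem in $X$ gives
$$\|K_fu\|_{L^2}^2\les\iint(rT)^{-1}|\wh f(re)|^2r^2\,dr\,de\approx T^{-1}\|f\|_{L^2}^2 .$$
For $K_f^*$ the computation is the same, with $-r^2$ in place of $r^2$ in $z$.
\end{proof}

Let $\mathcal E=\{(q,p):\ \big||q|^2-|p|^2-\omega_0\big|\le4\delta\omega_0,\ |q-p|\le3\kappa\}$.

\begin{proposition}\label{prop-K}
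For $|\sigma|\le\omega_0/10$,
\begin{align}
\|K_f^\#u\|_{L^2}&\lea T^{-5/8}\|w_Tf\|_{L^2}\|w_Tu\|_{L^2},\label{Ka}\\
|\jb{K_f^\#u,u'}|&\lea T^{-7/12}\|\varpi_T^{-1}f\|_{L^2}\|\varpi_1u\|_{H^1}\|\varpi_1u'\|_{H^1}.\label{Kb}
\end{align}
If $\wh f=|k|^{-2}k\cdot d(k)$, then \eqref{Ka} holds with $\|d\|_{C^M}$ in place of $\|w_Tf\|_{L^2}$. If $a$ is a Schwartz function supported in $\mathcal E$, then for all real $\sigma$
\begin{equation}\label{Kc}
\|a\circ K_f\|_{\cX^4_T}\lea\|\varpi_1f\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
Split any one of $f,u,u'$ at $|x|=T^{3/4}$. Use \eqref{K1} for the inner part and the bound $T^{1/4}$ for the outer part. This gives
\begin{equation}\label{one}
|\jb{K^\#_fu,u'}|\lea T^{-1/8}\|f\|_{L^2}\|u\|_{L^2}\|u'\|_{L^2}\quad\text{with a weight $w_T$ added on any one of $f,u,u'$.}
\end{equation}
So \eqref{Ka} holds if $f$ or $u$ is supported in $|x|\gtrsim T$. If both are supported in $|x|\le T/100$, the contribution is negligible. For the momenta $|p|\le1$ of $u$ this follows from \eqref{fast}. For $|p|\ge1/2$, nonstationary phase confines $e^{it\Delta}u$ to $|x|\ge T/20$ and $e^{-it\omega}\chi_\kappa f$ to $|x|\le T/50$.

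If $\wh f=|k|^{-2}k\cdot d$, let $f_\lambda$ be the part with $|k|\approx\lambda$. By \eqref{fast}, a layer of width $1/T$ in $\Theta$ meets $\{|k|\approx\lambda\}$ in measure $\les\lambda^2/T$. Schur's test and \eqref{K1} give $\|K_{f_\lambda}\|\les\min(\lambda,T^{-1/2}\lambda^{-1})\le T^{-1/4}$. The pieces with $\lambda\le T^{-3/4}$ contribute $T^{-3/4}$. The other pieces are negligible in $|x|\gtrsim T$. They therefore see only the part of $u$ in $|x|\gtrsim T$, and contribute $\lea T^{-1/4-1/2}$.

For \eqref{Kb}, decompose $u$ and $u'$ into dyadic shells in $x$. By \eqref{K1} and \eqref{one},
$$|\jb{K^\#_fu,u'}|\lea T^{-1/2}\|f\|_{L^2}\|w_Tu\|_{L^2}\|w_Tu'\|_{L^2}.$$
The momenta $|p|\ge T^{1/12}$ of $u'$ gain a further $T^{-1/12}$ at the cost of one derivative. For the other momenta, \eqref{fast} lets us assume $|k|\gtrsim T^{-1/12}$ on the spectrum of $f$. The kernel of $\wt F(t)$ is supported where $|x-y|=2t|k|\gtrsim T^{11/12}$. One of $u,u'$ then gains $T^{-11/24}$ from its weight, and we apply \eqref{one} with the weight on the other. This gives $T^{-7/12}\|f\|_{L^2}\|w_Tu\|_{L^2}\|w_Tu'\|_{H^1}$. By \eqref{comm}, a factor $x/T$ on $f$ becomes a factor $x/T$ or $p$ on $u$, up to harmless changes of $\varphi$ and $\chi_\kappa$. Inserting the weight proves \eqref{Kb}.

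In \eqref{Kc}, the kernel is negligible if $|\sigma|\ge\omega_0/10$. Otherwise, splitting $f$ at $|x|=T$ and using the Hausdorff--Young inequality, we see that \eqref{K4} is $\lea\|w_Tf\|_{L^2}$. We sum over the discs and insert the weight. The multiplier $a$ absorbs all powers of $p$.
\end{proof}

\section{Dynamics in an oscillatory field}

From now on $V\in\mX$ has small norm $\eps$, and is decomposed as in Lemma \ref{lem-V}.

\subsection{Time-ordered integrals}

For a Banach space $E$ and $T\ge2$, let
\begin{align*}
\|A\|_{\cN_TE}&=\sup_\sigma\Big\|\int e^{i\sigma t}\psi_TA\,dt\Big\|_E+T^{-10}\|A\|_{L^2(I_T;E)},\\
\|A\|_{\cW_TE}&=\inf_{A=A_1+A_2\text{ on }I_T}\ \|A_1\|_{\cA(E)}+T^{20}\|A_2\|_{L^\infty(I_T;E)} .
\end{align*}
For $T=1$ we use $L^1(I_1;E)$ and $L^\infty(I_1;E)$. Operator integrals are taken in the strong sense. The term with $T^{-10}$, and the remainder $A_2$, are always handled by a crude polynomial bound, which we omit. In particular, the estimates of Section 4 for constant arguments extend to arguments in $\cW_T$. A bounded product $E_1\times E_2\to E$ induces bounded products $\cN_T\times\cW_T\to\cN_T$ and $\cW_T\times\cW_T\to\cW_T$. Moreover,
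\begin{equation}\label{Duh}
\Big\|\int_{-\infty}^t\psi_SA\,ds\Big\|_{\cW_TE}\les1_{S\le2T}\log(2S)\|A\|_{\cN_SE}.
\end{equation}
Indeed, the integral is constant on $I_T$ unless $S\approx T$. In that case it equals $1_{[0,10T]}*(\psi_SA)$ on $I_T$. Mollify the indicator at scale $T^{-60}$. The result has a Fourier transform of $L^1$ norm $O(\log T)$, and the error is $O(T^{-30})$ in $L^2$.

\subsection{Normal form}

Let $\vartheta$ be a real even cutoff, equal to one near $0$ and supported in $[-\delta\omega_0,\delta\omega_0]$. There is a bounded, rapidly decreasing, purely imaginary function $h(t)$ such that $A=\vartheta(i\partial_t)A+i\partial_t(h*A)$ for all $A$. Set
$$V^{res}=\vartheta(i\partial_t)\wt V^{osc},\qquad\Sigma=h*\wt V^{osc},\qquad\Omega=e^\Sigma\Omega_1 .$$
Then $\Sigma^*=-\Sigma$, $\Omega_1(-\infty)=1$ and $i\Omega_1'=B\Omega_1$, with the self-adjoint generator
\begin{equation}\label{B}
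\begin{gathered}
B=V^{res}+\wt W+B^r,\qquad B^r=\wt V^r+B_2,\\
B_2=\sum_{n\ge1}(-\operatorname{ad}_\Sigma)^n\Big(\frac{\wt V}{n!}-\frac{\wt V^{osc}-V^{res}}{(n+1)!}\Big).
\end{gathered}
\end{equation}
A {\em factor} is an operator $\wt u(t-s)$ with $u$ band-limited, or an operator $\wt F(t)$ with general $F$. The shifts $s$ are always integrated against rapidly decreasing weights. So we may assume $t-s\approx T$ on $I_T$, and we may ignore fixed powers of $\jb s$.

\begin{lemma}\label{lem-loc}
(a) The commutator of two band-limited factors, with functions $u$ and $u'$, is a superposition of products of two factors whose functions are translates of $\nabla u$ and $\nabla u'$. The moments of the superposition grow polynomially in the shifts.

(b) Consider a product of $n$ factors, at most one of them not band-limited, and of one multiplier $b(p)$ which is Schwartz or equals $\jb p^{-20}p^\alpha$, $|\alpha|\le1$. This product can be written as $\int\wt F_y(t)e^{iy\cdot p}dy$. For $j\le3$ and every $M$, the norm $\|\jb y^M\varpi_T^{\pm1}F_y\|_{L^2_yH^j_x}$ is at most $C^n$ times the product of the norms of the factors. Here one factor is measured in $H^j$, or two in $L^4$, and the others in $L^\infty$. A factor that is not band-limited must be measured in $H^j$. The weight may be put on any one factor.
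\end{lemma}

\begin{proof}
(a) The factors are superpositions of $e^{ik\cdot(x+2tp)}$ and $e^{il\cdot(x+2t'p)}$, which commute up to the phase $e^{\pm2i(t-t')k\cdot l}$. Write this phase minus one as $k\cdot l$ times a smooth function. Cut that function off to bounded $(k,l)$, and expand it in a Fourier integral.

(b) Conjugate by $e^{it\Delta}$. Then $F_y$ is the kernel of the product on a translate of the diagonal, so we must bound Hilbert--Schmidt norms of iterated commutators with $x$ and $p$. The factors are now $e^{is\Delta}ue^{-is\Delta}$ and $F$. A commutator with $x$ replaces $u$ by a multiple of $s\nabla u$, annihilates $F$, and differentiates $b$. A commutator with $p$ differentiates $u$ or $F$. Powers of $\jb p$ pass boundedly through band-limited factors. We can thus move a factor $\jb p^{-2}$ from $b$ to each distinguished factor and apply \eqref{KSS}. The same commutators allow us to insert the weight.
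\end{proof}

Call a factor a {\em gradient} if its function is a translate of a derivative, of order at least one, of $v$, $\bar v$ or $W$. We apply Lemma \ref{lem-loc}(a) to the two innermost commutators in \eqref{B}, in the terms without $V^r$. Then $B_2$ is a superposition of products of $n\ge2$ factors. Each product contains either exactly one factor $\wt V^r(t)$, or at least $\min(n,3)$ gradients.

\begin{proposition}\label{prop-B}
(a) The norm of $B$ in $\cN_T$, as an operator from $\varpi_1^{-1}H^2$ to $H^2$, is $\lea\eps T^{-5/8}$. As an operator on $H^2$ or on $\varpi_1^{-1}H^2$, it is $\les\eps T^{-1/10}$. Hence left and right multiplication by $B$ map $\cW_T\cX^r$ to $\cN_T\cX^r$ with norm $\les\eps T^{-1/10}$.

(b) Let $b\in\cS_\theta$, $\theta>0$. Then $B^rb$ and $bB^r$ have the form $\int\wt F_ye^{iy\cdot p}dy$ with $\int\jb y^M\|F_y\|_{\cR^3}dy\les\eps$, and
$$\|B^rb\|_{\cN_T\cX^4_T}+\|[B^r,m^\theta]\|_{\cN_T\cX^2_T}\les\eps T^{-1/2+\eta}.$$
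For $B_2$ one may replace $\eps$ by $\eps^2$. All terms of $B_2$, except those purely quadratic in $V^{osc}$, gain a further factor $T^{-1/3}$.

(c) Let $A=b_1V^{res}b_2$, where $b_i\in\cS_{\theta_i}$, $\theta_i\in\RR$ and $\theta=\theta_1+\theta_2>0$. Then $A$ obeys the bounds in (a), and $\|A\|_{\cN_T\cX^4_T}\lea\eps$. Moreover,
\begin{align*}
T^{1/2}\|A\|_{\cN_T\cX^4_T}+\|A\|_{\cN_T\cX^2_T}&\lea\eps&&\text{if }\theta\ge1-\delta,\\
T^{1/2}\|A\|_{\cN_T\cX^2_T}&\lea\eps&&\text{if }\theta\ge2-2\delta .
\end{align*}
\end{proposition}

\begin{proof}
(a) We show that $K=\int e^{i\sigma t}\psi_TBdt$ satisfies
\begin{equation}\label{goal}
\|Ku\|_{H^2}\lea\eps T^{-5/8}\|w_Tu\|_{H^2},
\end{equation}
using only two derivatives of $V^r$. By \eqref{comm}, $[x/T,K]$ then obeys the same bound. Inserting the weight and using \eqref{weights} proves (a).

The term $\wt W$ is negligible. In $V^{res}$ we may replace $v$ by $\psi_T^*v$. By Lemma \ref{lem-V} and the definition of $\cP$, we obtain a superposition of operators $K_f^\#$. Those with $|\sigma|\ge\omega_0/10$ are negligible, because of the supports of $\vartheta$ and $\Pi_+$. So \eqref{goal} follows from \eqref{Ka}.

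Splitting $u$ at $|x|=T$ gives
$$\|e^{it\Delta}u\|_{L^4(t\approx T;L^4)}\lea T^{-1/4}\|w_Tu\|_{L^2},\qquad\|\wt F(t)u\|_{H^2}\lea T^{-1/2}\|F\|\,\|w_Tu\|_{H^2},$$
where $\|F\|$ is the $H^2$ norm, or the $L^4$ norm if $F$ is band-limited. For $\wt V^r$ and for products of two gradients, we use the first bound, H\"older's inequality, and the $L^4_{t,x}$ Strichartz estimate for the test function. For all other products, we use the second bound on the rightmost factor, and \eqref{vdecay} or the algebra property of $H^2$ on the others. In every case the result is $\lea\eps T^{-3/4+\eta}$.

(b) The representation and the extra gains follow from Lemma \ref{lem-loc}(b) and \eqref{vdecay}. Next write
$$B^rb=(B^rm^{\theta/2})(m^{-\theta/2}b),\qquad[B^r,m^\theta]=[B^rm^{\theta/2}+m^{\theta/2}B^r,m^{\theta/2}].$$
Factoring a difference of squares shows that $m^{\theta/2}(p)-m^{\theta/2}(q)$ is the sum of a null multiplier and a transposed one. Now apply Lemma \ref{lem-free}(a).

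(c) It suffices to treat $v$, since $\bar v$ gives adjoints. The kernel of $\vartheta(i\partial_t)\wt v$ is supported well inside $\mathcal E$. On $\mathcal E$ we have $m(q)\approx m(p)$ and $2|p||k|\ge(1-5\delta)\omega_0$, where $k=q-p$. Therefore
\begin{equation}\label{mass}
m(p)^{1-2\delta}\les G(k),\qquad|k|^{-1}\les|p|\qquad\text{on }\mathcal E .
\end{equation}
If $\theta>j(1-2\delta)$ with $j\in\{0,1,2\}$, it follows that
\begin{equation}\label{massrep}
b_1\big(\vartheta(i\partial_t)\wt v\big)b_2=\vartheta(i\partial_t)\big(a\circ\wt{G^j\nabla v}\big)
\end{equation}
for a vector-valued Schwartz function $a$ supported in $\mathcal E$. In particular $a$ is a null multiplier. We apply \eqref{Kc} to the components in $\cA(L^2_1)$ of the norm $\cP$, and Lemma \ref{lem-free}(a) to obtain the bounds in $\cX^2_T$. Finally, a Schwartz multiplier acts as a rapidly convergent superposition of left and right translations, so it preserves (a).
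\end{proof}

\subsection{Excitations of the background}

For $b\in\cS_1$ set
$$Y=(\Omega_1-1)b,\qquad Z=\Omega_1m\Omega_1^*-m,$$
so that $iY'=BY+Bb$ and $iZ'=[B,Z]+[B,m]$. Let $Y^{res},Y^W,Y^r$ and $Z^{res},Z^W,Z^r$ be the first Duhamel iterates generated by the three parts of $B$. A subscript $S$ means that the source is multiplied by $\psi_S$. Set
$$Y^{oo}=-i\int_{-\infty}^tV^{res}Y^{res}ds,\qquad Z^{oo}=-i\int_{-\infty}^t[V^{res},Z^{res}]ds,$$
and let $Y^\sharp$ and $Z^\sharp$ be the sums of all remaining iterates. Since $\varpi_1W\in L^4$ and $\varpi_1\nabla W\in L^2$, we have $\|Y^W\|_{\cW_T\cX^4}+\|Z^W\|_{\cW_T\cX^2}\les\eps$. Proposition \ref{prop-B}(c) and \eqref{Duh} give $\|Y^{res}\|_{\cW_T\cX^4}+\|Z^{res}\|_{\cW_T\cX^4}\lea\eps$.

\begin{proposition}\label{prop-Z}
The operator $\Omega_1$ on $\varpi_1^{-1}H^2$ is bounded in $\cW_T$, uniformly in $T$. Moreover,
\begin{gather}
\|(Y^{oo},Z^{oo})\|_{\cW_T\cX^2}\lea\eps^2,\qquad\|(Y^\sharp,Z^\sharp)\|_{\cW_T\cX^2}\les\eps^2,\label{Z1}\\
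T^\eta\|Z\|_{\cW_T\cX^4_T}+\|Z\|_{\cW_T\cX^4}+\|Z-Z^{res}\|_{\cW_T\cX^2}+\|Zm_1\|_{\cW_T\cX^2}\lea\eps T^\eta.\label{Z2}
\end{gather}
\end{proposition}

\begin{proof}
By Proposition \ref{prop-B}(a) and \eqref{Duh}, one Duhamel iteration maps functions of size $T^{1/20}$ in $\cW_T$ to functions of size $C\eps$. This proves the claim on $\Omega_1$, and it reduces \eqref{Z1} to the second iterates. For these we estimate, in $\cN_T\cX^2$, the product of $B$ with each piece of a first iterate.

The pieces with $S\le T^{1/100}$ have norm $\les\eps S$ in $\cX^2$. They contribute $\eps^2T^{-9/100}$. For larger $S$, let $K_S=\int_{-\infty}^t\psi_SB^rds$ and $b'=b/m_1\in\cS_\delta$, and write
\begin{equation}\label{Yr}
iY_S^r=[K_S,m_1]b'+m_1K_Sb'.
\end{equation}
The first term is $\lea\eps S^\eta$ in $\cX^2$, and so is $Z^r_S$. Hence they also contribute a negative power of $T$, as does $Z^W$. For the second term, \eqref{prod} and Proposition \ref{prop-B} give
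$$\|(Bm_1)(K_Sb')\|_{\cN_T\cX^2}\lea\eps^2T^\eta S^{-1/2+\eta}\les\eps^2T^{-1/300}.$$
For $Y^W$ we split $W$ smoothly at $|x|=T^{1/100}$. The inner part is treated like the early pieces. The outer part has norm $\les\eps T^{-1/200}$ in $\cX^4_T$, and is treated like \eqref{Yr}.

Finally let $A$ be $Y^{res}_S$ or $Z^{res}_S$, with $S\ge T^{1/100}$. Then
\begin{align*}
\|\big((B-V^{res})m^\delta\big)(m^{-\delta}A)\|_{\cN_T\cX^2}&\lea\eps^2T^\eta S^{-1/2},\\
\|(V^{res}m_1)(m_1^{-1}A)\|_{\cN_T\cX^2_T}&\lea\eps^2T^{-1/2}.
\end{align*}
Products with $B$ on the right are adjoints of these. Thus all contributions to the second iterates are summable in $T$, except those to $Y^{oo}$ and $Z^{oo}$, which are $\lea\eps^2$. This proves \eqref{Z1}. Adding the bounds of Proposition \ref{prop-B} on the first iterates gives \eqref{Z2}.
\end{proof}

Since $\mu=m^2$, we have
\begin{equation}\label{Q}
Q=e^\Sigma Q_1e^{-\Sigma}+(e^\Sigma\mu e^{-\Sigma}-\mu),\qquad Q_1=Zm+mZ+Z^2+1_{t\ge0}\Omega_1Q_0\Omega_1^* .
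\end{equation}
The operator $\varpi_1LQ_0L\varpi_1$ has trace norm $O(\eps_0)$. So the last term is $\sum_j\lambda_j|u_j(t)\rangle\langle u_j'(t)|$, where $\sum|\lambda_j|\les\eps_0$ and the $u_j,u_j'$ are bounded in $\cW_T(\varpi_1^{-1}H^2)$. Below it is always estimated in the same way as $(Z^\sharp)^2$, and it contributes $O(\eps_0)$.

\section{Nonlinear decay}

\subsection{Density estimates}

Let
$$\|A\|_{\cL_T}=\sum_{|\alpha|\le1}\|\varpi_T^{1/2}e^{it\Delta}p^\alpha A(t)\|_{L^4(I_T\times\RR^2;L^2_y)} .$$
By the Cauchy--Schwarz inequality and Lemma \ref{lem-free}(b),
\begin{equation}\label{LL}
\|\varpi_T\rho[p^\alpha A_1A_2^*p^{\alpha'}]\|_{L^2(I_T;L^2)}\le\|A_1\|_{\cL_T}\|A_2\|_{\cL_T},\qquad\|A\|_{\cL_T}\lea T^{-1/4}\|A\|_{L^\infty(I_T;\cX^4)}.
\end{equation}
The bound \eqref{Z2} loses $T^\eta$, and we cannot afford this loss twice. The next lemma removes it.

\begin{lemma}\label{lem-L}
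For $\theta>0$, $\sum_S\|[K_S,m^\theta]\|_{\cL_T}\les\eps T^{-1/4}$. Consequently $\|Z\|_{\cL_T}+\|e^\Sigma Z\|_{\cL_T}\lea\eps T^{-1/4}$.
\end{lemma}

\begin{proof}
Let $A=[K_S,m^\theta]$. If $S\approx T$, the Strichartz inequality bounds $\|A\|_{\cL_T}$ by $\|A\|_{\cW_T\cX^2_T}\lea\eps T^{-1/2+\eta}$. If $S\ll T$, we use Proposition \ref{prop-B}(b) and $\|e^{i(t-s)\Delta}F\|_{L^2\to L^\infty}\les T^{-1}\|F\|_{L^2}$. For $t\in I_T$ they give
$$\|\varpi_Te^{it\Delta}p^\alpha A\|_{L^2_xL^2_y}\les\eps S^{-1/2+\eta},\qquad\|e^{it\Delta}p^\alpha A\|_{L^\infty_xL^2_y}\les\eps T^{-1}S^\eta .$$
Hence $\|A\|_{\cL_T}\les\eps T^{-1/4}S^{-1/4+\eta}$, which is summable. This treats $Z^r$. The other parts of $Z$ are $\lea\eps$ in $\cX^4$. So is $(e^\Sigma-1)Z$, by \eqref{vdecay}, \eqref{prod} and the first bound in \eqref{Z2}.
\end{proof}

\begin{proposition}\label{prop-R}
Let $b\in\cS_1$ and $|\alpha|,|\alpha'|\le1$, and let $Z^\ell$ be the part of $Z$ that is linear in $V$. Then
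$$\|\rho[p^\alpha Z^\ell b]\|_\cR\les\eps,\qquad\|\rho[p^\alpha(Z-Z^\ell)b]\|_\cR\les\eps^2,\qquad\|N_{\alpha\alpha'}\|_\cR\les\eps_0+\eps^2 .$$
If $b$ is replaced by $be^{iy\cdot p}$, the constants grow polynomially in $y$.
\end{proposition}

\begin{proof}
{\em First iterates.} For $Z^rb$ we use Proposition \ref{prop-B}(b) and Lemma \ref{lem-free}(d); the part $B_2$ contributes $\eps^2$. For $Z^{res}b$ we use the same lemma and \eqref{massrep} with $j=2$, since $G^2\nabla v\in\cR^1$. For $Z^Wb$, the null multiplier cancels the singularity $|k|^{-1}$ of $\wh W$. The Fourier transform of the density, and $|k|\nabla_k$ of it, are then $O(\eps\jb{tk}^{-M})$. A dyadic sum in $k$ bounds this density by $\eps/T$ in $L^2_T$.

{\em Higher iterates.} From $Z\Omega_1=[\Omega_1,m]$ we obtain $Zb=[Y,m]-ZY$. Removing the first iterates leaves
$$(Z^{oo}+Z^\sharp)b=[Y^{oo}+Y^\sharp,m]-ZY .$$
We estimate the density in $L^2(I_T;L^2_T)$, where the bound $\lea\eps^2T^{-1/2+3\eta/4}$ suffices. The commutator contributes $\lea\eps^2T^{-1/2}$, by Lemma \ref{lem-free}(c) and \eqref{Z1} with $b\jb p^{20}$ in place of $b$.

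By \eqref{Yr} and Lemma \ref{lem-L}, $Y=Y_1-i\sum_Sm_1K_Sb'$ with $\|Y_1^*\|_{\cL_T}\lea\eps T^{-1/4}$. So \eqref{LL} treats $ZY_1$. It also treats the terms with $S\le T^{3/4}$, because $\|K_Sb'\|_{\cX^4}\lea\eps S^\eta$.

For $S\ge T^{3/4}$, factor $b'=b_1b_2$ with $b_i\in\cS_{\delta/2}$. Test the density against $\psi_Tg$ with $\|\varpi_T^{-1}g\|_{L^2}\le1$. The pairing is
$$\int\psi_T\Tr\Big((\varpi_T^{-1}b_2\wt g)\,(p^\alpha Zm_1\varpi_1)\,(\varpi_1^{-1}K_Sb_1\varpi_T)\Big)dt .$$
By Lemma \ref{lem-free}(a) and \eqref{Z2}, the three operators are of size $1$ in $\cN_T\mS^4$, $\eps T^\eta$ in $\cW_T\mS^2$, and $\eps S^{-3/4+\eta}$ in $\cW_T\mS^4$. The pairing is thus $\lea\eps^2T^{-9/16+2\eta}$. This proves the first two estimates.

We record a consequence. Let $\cB$ be a product of factors, and write $\jb p^{-20}p^{\alpha'}\cB=\int\wt F_ye^{iy\cdot p}dy$ by Lemma \ref{lem-loc}(b). Cyclicity of the trace and the above estimates, with $b=m\jb p^{20}e^{iy\cdot p}$, give
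\begin{equation}\label{cross}
\int_{I_T}|\Tr(p^{\alpha'}\cB p^\alpha Zm)|\,dt\les\eps T^{-1/2+\eta}\|\jb y^M\varpi_T^{-1}F_y\|_{L^2(I_T;L^2_{x,y})}.
\end{equation}
Taking adjoints gives the analogous bound for $mZ$.

{\em The moments.} By \eqref{Q}, $Q-Q^\ell$ is the sum of four terms.
\begin{itemize}
\item The term $(Z-Z^\ell)m+m(Z-Z^\ell)$ was just estimated.
\item The term $e^\Sigma(Z^2+1_{t\ge0}\Omega_1Q_0\Omega_1^*)e^{-\Sigma}$ is bounded by \eqref{LL} and Lemma \ref{lem-L}.
\item The term $e^\Sigma(Zm+mZ)e^{-\Sigma}-(Zm+mZ)$ is tested against $g$ and bounded by \eqref{cross}. The products contain $\wt g$ and at least one factor $\Sigma$, which gains $T^{-1/2}$.
\item In $e^\Sigma\mu e^{-\Sigma}-\mu-[\Sigma,\mu]$, the commutator $[\wt v,\mu]$ is a Schwartz multiplier applied to $\wt{\nabla v}$. The next commutator yields a second gradient, for the same reason or by Lemma \ref{lem-loc}(a). So this term is $\lea\eps^2/T$ in $\cX^2_T$ at each time.
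\end{itemize}
This proves the last estimate.
\end{proof}

\subsection{Forcing of the plasmons}

\begin{proposition}\label{prop-P}
For $|\alpha|,|\alpha'|\le1$, $\|N_{\alpha\alpha'}\|_\cF\les\eps_0+\eps^2$.
\end{proposition}

\begin{proof}
By duality, we must prove
\begin{equation}\label{dual}
\Big|\iint\psi_TN_{\alpha\alpha'}\,g\,dxdt\Big|\les(\eps_0+\eps^2)T^{-1/2+10\delta}
\end{equation}
whenever $\bar g=\Pi_+^*\Lambda_T^{-1}(\varpi_Tg_0)$ and $\|g_0\|_{L^2}\le1$. Lemma \ref{lem-emb} applies to $\bar g$ with $\theta=-1$.

Expand $\Omega\mu\Omega^*$ in powers of $V^{osc}$ and $V-V^{osc}$. The purely quadratic term in $V^{osc}$ commutes with time translations. The time spectrum of its moments is therefore within $2\delta\omega_0$ of $\{0,\pm2\omega_0\}$, and these moments grow at most polynomially. So this term is negligible in \eqref{dual}. The linear terms are absent from $N_{\alpha\alpha'}$ by definition. Our identities and estimates hold for each homogeneous component separately. We may thus {\em discard} these two kinds of terms wherever they occur.

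Let $\mg=p^{\alpha'}\wt gp^\alpha$, $\mg^{res}=\vartheta(i\partial_t)\mg$, $\ms=h*\mg$ and $\cB=e^{-\Sigma}\mg e^\Sigma-\mg-[\ms,B]$. We use \eqref{Q}, $\mg=\mg^{res}+i\ms'$ and $iQ_1'=[B,\mu+Q_1]$. An integration by parts gives
\begin{equation}\label{four}
\int\psi_T\Tr(\mg Q)=\int\psi_T\Tr(\cB\mu)+\int\psi_T\Tr(\cB Q_1)-i\int\psi_T'\Tr(\ms Q_1)+\int\psi_T\Tr(\mg^{res}Q_1).
\end{equation}
We commute $p^{\alpha'}$ and $p^\alpha$ to the two ends of each product in $\cB$. By Lemma \ref{lem-loc}(a), each product then contains one factor made of $g$, and a factor which is a gradient or is made of $V^r$.

{\em First term.} The products that contain $W$ are negligible. Those of degree at least three in $V^{osc}$, without $V^r$, contain three gradients by Lemma \ref{lem-loc}(a). Those containing $V^r$ are multiples of $\Tr(\wt V^r\operatorname{ad}_\Sigma^n[\mu,\ms])$ with $n\ge1$, and the first commutator with $\Sigma$ yields a gradient. The decay of $\mu$ can be distributed among the band-limited factors. By \eqref{KSS}, the total is
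$$\lea\|\varpi_T^{-1}g\|_{L^4}\|\varpi_T\nabla v\|_{L^4}\big(\|\nabla v\|_{L^4}^2+\|V^r\|_{L^2}\big)\lea\eps^2T^{-3/4+\eta},$$
where the norms are spacetime norms over $t\approx T$.

{\em Second term.} For $Zm+mZ$ we use \eqref{cross}. By Lemma \ref{lem-loc}(b), the norm of $F_y$ there is $\lea\eps T^{-1/4}$. For $Z^2$, write a product as $\cB_1\wt g\cB_2$. Taking adjoints if needed, we may assume that $\cB_2$ contains $V^r$ if it is present, and a gradient otherwise. Lemma \ref{lem-free}(b) gives, for any factor,
$$\|\wt uA\|_{\mS^2}\lea T^{-1/2}\|\varpi_T^{-1}u\|_{L^4}\|\varpi_1\jb pA\|_{\mS^4}.$$
By \eqref{weights} and \eqref{vdecay}, $\cB_1^*$ has norm $\lea1$ on $\varpi_1^{-1}H^1$. We apply the last inequality to $\wt g^{\,*}$ and to the rightmost factor of $\cB_2$, and bound the other factors of $\cB_2$ in $L^\infty$. This gives
\begin{align*}
\|\wt g^{\,*}\cB_1^*p^{\alpha'}Z\|_{\mS^2}&\lea\eps T^{-1/2+\eta}\|\varpi_T^{-1}g\|_{L^4_x},\\
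\|\cB_2p^\alpha Z\|_{\mS^2}&\lea\eps T^\eta\big(\eps T^{-1}+T^{-1/2}\|V^r(t)\|_{H^3}\big).
\end{align*}
The time integral of the product is $\lea\eps^2T^{-3/4+2\eta}$.

{\em Third term.} We have $|\psi_T'|\les1/T$ and $\|\varpi_T^{-1}g\|_{L^2}\les T^{1/2}$. By \eqref{cross} and Lemma \ref{lem-free}(b), this term is $\lea T^{-1+2\eta}$. After the linear part is discarded, it carries the factor $\eps_0+\eps^2$.

{\em Fourth term.} As in \eqref{massrep}, the bounds \eqref{mass} show that $\mg^{res}m_1$ and $m_1\mg^{res}$ have the form $\vartheta(i\partial_t)(a\circ\wt{Gg})$, with a Schwartz null multiplier $a$. Lemmas \ref{lem-emb} and \ref{lem-free}(c) give
\begin{equation}\label{key}
\Big|\int\psi_T\Tr(\mg^{res}m_1A)dt\Big|+\Big|\int\psi_T\Tr(m_1\mg^{res}A)dt\Big|\les T^{-1/2+8\delta}\|A\|_{\cW_T\cX^2}.
\end{equation}
In $Zm+mZ$, the parts of $Z$ that are not discarded are $Z^\sharp$ and the first iterate of those terms of $B_2$ which gain $T^{-1/3}$. Both are $O(\eps^2)$ in $\cW_T\cX^2$, uniformly in $T$. So \eqref{key} applies.

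In $Z^2$ we discard $(Z^{res})^2$. Let $Z_*=Z-Z^{res}$. The operators $Z_*$ and $Z_S^{res}$, for $S\le T^{1/100}$, are $O(\eps T^{1/100})$ in $\cW_T\cX^2$. We sum \eqref{Kb} over an orthonormal basis, using the bound on $g$ in $\cA$. This bounds the contribution of their products by $\eps^2T^{-7/12+1/40}$. For $S\ge T^{1/100}$, Proposition \ref{prop-B}(c) gives
$$\|(m_1^{-1}Z_S^{res})Z_*\|_{\cW_T\cX^2}\lea\eps^2S^{-1/10}T^\eta\les\eps^2T^{-1/2000}.$$
Thus \eqref{key} applies to $Z^{res}_SZ_*$ and to its adjoint. This proves \eqref{dual}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

{\em Existence.} In \eqref{F} it remains to estimate $F_1=(1+\partial_t)^{-2}\chi(\nabla V\otimes\nabla V)$, where $\chi$ may be enlarged. Put $E=\nabla(V^r+W)$, so that $\|E\|_{\cR^2}\les\eps$. We work on $I_T$, with the weight $\varpi_T$.
\begin{itemize}
\item The term $\nabla V^{osc}\otimes\nabla V^{osc}$ is $\lea\eps^2T^{-1/2}$ in $L^2_{t,x}$, and it has no spectrum near $\tau=\omega_0$.
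\item The mixed terms are $\lea\eps^2T^{-3/4+\eta}$ in $L^2_{t,x}\cap L^{4/3}_{t,x}$.
\item The term $E\otimes E$ is $O(\eps^2T^{-1+2\eta})$ in $L^1_tL^2_x$, and $(1+\partial_t)^{-2}$ maps $L^1_t$ to $L^1_t\cap L^2_t$.
\end{itemize}
By Lemma \ref{lem-emb} and duality, $\|F_1\|_\cF\les\eps^2$. Propositions \ref{prop-G}, \ref{prop-R} and \ref{prop-P}, with $\nabla N=i\rho[[p,Q-Q^\ell]]$, now give
$$\|\Phi(V)\|_\mX\les\eps_0+\|V\|_\mX^2 .$$
All our estimates were made term by term on geometrically convergent expansions. The part of $\Phi$ of degree $n$ in $V$ is bounded by $C(\eps_0+1_{n\ge2})(C\|V\|_\mX)^n$. By polarization, $\Phi$ has Lipschitz constant $O(\eps_0)$ on a ball of radius $C\eps_0$. It has a fixed point there, which solves \eqref{Hartree} by Section \ref{sec-res}.

{\em Decay.} Set $E^{osc}=-\nabla V^{osc}$ and $E^r=-\nabla(V^r+W)$. Their bounds are in Lemma \ref{lem-V} and Proposition \ref{prop-G}. For the density we use \eqref{Q}. By Lemma \ref{lem-free}(b), the kernel of $e^{it\Delta}e^\Sigma Z$ is $\lea\eps_0T^{-1/2+\eta}$ in $W^{1,4}_xL^2_y\subset L^\infty_xL^2_y$. The kernel of $e^{it\Delta}e^\Sigma m$ is bounded in $L^\infty_xL^2_y$. The operator $e^\Sigma\mu e^{-\Sigma}-\mu$ contains a gradient, so it is $\lea\eps_0T^{-1/2}$ in $\cX^4_T$. This norm controls the density in $L^4\cap L^\infty$. The stated decay follows after decreasing $\eta$.

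{\em Scattering.} By Proposition \ref{prop-B} and \eqref{Z2}, the increments of $Z$ on $I_T$ are $\lea\eps_0T^{-1/2+\eta}$ in $\mS^4$. Those of $\Omega_1Q_0\Omega_1^*$ obey the same bound in $\mS^1$. The increments of $Zm$ are summable in $\mS^2$, by Proposition \ref{prop-B} and the proof of Proposition \ref{prop-Z}. Hence $Q_1$ converges in $\mS^2$, and in $\mS^4$ at the stated rate. Finally, for $r=2,4$,
$$\|Q-Q_1\|_{\mS^r}\les\|\Sigma\|\,\|Q_1\|_{\mS^2}+\|[\Sigma,\mu]\|_{\mS^r},\qquad\|[\Sigma,\mu]\|_{\mS^r}\les|h|*\|\nabla v\|_{L^r_x}.$$
This tends to zero for $r=2$, and it is $\lea\eps_0T^{-1/2}$ for $r=4$.

{\em Uniqueness.} Let $V_1,V_2$ be solutions on a bounded interval, with propagators $U_1,U_2$, and let $\varrho=V_1-V_2$. Write $\gamma_i-\mu$ as $Q_1$ is written in \eqref{Q}, with $Z_i=U_imU_i^*-m$. The $U_i$ are bounded on $H^2$, and $LZ_i$ is bounded in $\mS^2$. The conservation laws of Section \ref{sec-res} show that $(\partial_t^2+\Delta^2+\omega_0^2)\varrho$ is a sum of Riesz transforms of the differences of the second moments and of $\nabla V_i\otimes\nabla V_i$. The initial data for this equation vanish. In particular $\chi\varrho\in L^2_x$, and so $\varrho\in L^2_tH^3$. By Duhamel's formula, the moments $\rho_{p^\alpha(\gamma_1-\gamma_2)p^{\alpha'}}$ are bounded in $L^2$ by $C\int_0^t\|\varrho\|_{H^3}ds$. Using the above equation for $|k|\le2$ and Poisson's equation for $|k|\ge1$, we get
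$$\|\varrho(t)\|_{H^3}\les\int_0^t\big(1+\|\nabla V_1\|_{L^2}+\|\nabla V_2\|_{L^2}\big)\|\varrho\|_{H^3}\,ds .$$
Hence $\varrho=0$, and the proof is complete. \qed

\end{document}
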